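\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{mainthm}{Theorem}
\newtheorem{Hyp}{Hypothesis}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\CC}{\mathscr{C}}
\newcommand{\Sob}{\mathcal{S}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\f}{\mathfrak{f}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\e}{\mathfrak{e}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\covol}{\operatorname{covol}}

\title{Periods and Level Aspect Subconvexity for $\GL_n\times\GL_n$}
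\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $F$ be a number field, $n\geqslant2$, and $\pi_1,\pi_2$ two cuspidal representations of $\GL_n(\A_F)$ with the same squarefree conductor, of norm $q$. Suppose that the product of their central characters has conductor of norm $f>1$. We show that $L(\pi_1\otimes\pi_2,\frac12)\ll q^{(n-1)/2+\eps}f^{1/4-1/(16n)}$, which improves on the convexity bound by $f^{-1/(16n)}$. In particular, subconvexity holds in every rank for two newforms of the same prime level whose nebentypus characters are not inverse to each other. We also obtain a power saving for arbitrary conductors when the nebentypus is primitive, and a Weyl-type saving, independent of $n$, for smooth conductors. The proof applies Burgess's method to the Eisenstein series inside the Rankin--Selberg period.
\end{abstract}

\maketitle
\tableofcontents

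\section{Introduction}

Periods of automorphic forms give subconvex bounds in the level aspect for Rankin--Selberg and triple product $L$-functions on $\GL_2$ over any number field \cite{Ve,MV,Za,HMN,HY}. In general rank, the known subconvex bounds require the local parameters to grow uniformly \cite{Ne,Ma,HN1,HN2}. A newform of prime level on $\GL_n$ is at the opposite extreme, since at least $n-2$ of its parameters are unramified. In this paper we prove subconvexity for pairs of such forms, for all $n$.

\subsection{The idea of the proof}

In this informal discussion $F=\mathbb Q$ and $q$ is prime. Let $\varphi_1,\varphi_2$ be newforms of level $q$ on $\GL_n$, of mean square one. The Rankin--Selberg method expresses $L(\pi_1\otimes\pi_2,\frac12)$ as a period $\int\varphi_1\varphi_2E$, with $E$ a mirabolic Eisenstein series.

For $n=2$, Zacharias \cite{Za} takes $\varphi_2$ to be a translate of a fixed form. He expands $\|\varphi_2E\|^2$ in two ways and amplifies the resulting reciprocity formula. A formula of this kind now exists for all $n$ \cite{DJN}. For $n>2$, however, the family has $q^{n-1}$ members, while convexity bounds each squared central value by $q^{n/2}$. So even the Lindel\"of hypothesis on average does not recover convexity.

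We let both forms vary, and we use no family and no amplifier. Let $\chi$ be the inverse of the product of the two nebentypus characters, and assume $\chi\neq1$. The $L$-function has conductor $q^{2n-1}$, so it is a sum of $q^{n-1/2}$ terms. The period is taken over a space of volume $q^{n-1}$. The excess $q^{1/2}$ appears in $E$, whose value at a typical point is a character sum
\begin{equation}\label{model}
\sum_{x\in\Lambda,\ \|x\|\leqslant1}\chi(l(x))
\end{equation}
with about $q^{1/2}$ terms. Here $\Lambda\subset\mathbb R^n$ is a lattice and $l:\Lambda\to\mathbb Z/q\mathbb Z$ is linear. The trivial bound for \eqref{model} gives exactly the convexity bound, so any cancellation gives subconvexity.

Burgess's method gives cancellation, provided that none of $\Lambda$, $\ker l$ and their duals has an unusually short vector. The exceptional points lie high in the cusps, and it remains to show that $|\varphi_i|^2$ has little mass there. This mass is bounded by a second Rankin--Selberg period, for $\pi_i\otimes\tilde\pi_i$ at $s=1+\eps$, where an essentially sharp estimate is available.

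\subsection{Statement of the results}

Fix a number field $F$ with ring of integers $\OO$, and an integer $n\geqslant2$. Let $\pi_1,\pi_2$ be unitary cuspidal automorphic representations of $\GL_n(\A_F)$, with central characters $\omega_1,\omega_2$. We work under the following assumption.

\begin{Hyp}\label{Hyp}
\begin{enumerate}
\item $\pi_1$ and $\pi_2$ have the same finite conductor $\q$.
\item For each prime $\p$ with $\p^2\mid\q$, at least one of $\omega_1,\omega_2$ has conductor exponent $\operatorname{ord}_\p\q$ at $\p$.
\item The finite conductor $\f$ of $\omega=\omega_1\omega_2$ is not $\OO$.
\end{enumerate}
\end{Hyp}

Condition (2) is empty when $\q$ is squarefree, and it is automatic when $\f=\q$. Write $q$ and $f$ for the norms of $\q$ and $\f$. Let $T\geqslant2$ bound the archimedean analytic conductors of $\pi_1$ and $\pi_2$.

By Lemma \ref{LemmaConductor}, the conductor of $\pi_1\otimes\pi_2$ has norm $q^{2n-2}f$. The convexity bound in the level aspect is therefore
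\[
L(\pi_1\otimes\pi_2,\tfrac12)\ll q^{\frac{n-1}2+\eps}f^{\frac14}.
\]
In the theorems below, $\eps>0$ is arbitrary, and the exponent $A$ and the implied constants depend only on $n,F,\eps$.

\subsubsection{A bound of Burgess type}

\begin{mainthm}\label{Theorem1}
Assume Hypothesis \ref{Hyp}, and suppose that $\f$ is squarefree. Then
\[
L(\pi_1\otimes\pi_2,\tfrac12)\ll T^Aq^{\frac{n-1}2+\eps}f^{\frac14-\frac1{16n}}.
\]
In particular, if $\pi_1,\pi_2$ have the same prime conductor $\q$ and $\omega_1\omega_2$ is ramified at $\q$, then
\[
L(\pi_1\otimes\pi_2,\tfrac12)\ll T^Aq^{\frac{2n-1}4-\frac1{16n}+\eps}.
\]
\end{mainthm}

Formally setting $n=1$ gives Burgess's exponent $\frac3{16}$. We assume neither temperedness nor self-duality, and the saving does not depend on the quality of the known bounds towards the Ramanujan conjecture.

\subsubsection{Arbitrary conductors and smooth conductors}

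\begin{mainthm}\label{Theorem2}
Under Hypothesis \ref{Hyp} alone,
\[
L(\pi_1\otimes\pi_2,\tfrac12)\ll T^Aq^{\frac{n-1}2+\eps}f^{\frac14-\frac1{96n^2}}.
\]
In particular, subconvexity in the level aspect holds whenever $\pi_1$, $\pi_2$ and $\omega_1\omega_2$ have the same conductor.
\end{mainthm}

\begin{mainthm}\label{Theorem3}
Assume Hypothesis \ref{Hyp}, and suppose that $\f=\f_1\f_2$ is squarefree, with $\f_i$ of norm $f_i$. Then
\[
L(\pi_1\otimes\pi_2,\tfrac12)\ll T^Aq^{\frac{n-1}2+\eps}\big(f_1^{1/2}+f_2^{1/4}\big).
\]
If all prime factors of $\f$ have norm at most $f^\eta$, the last factor can be replaced by $f^{1/6+\eta/4}$.
\end{mainthm}

Twisting $\pi_1$ by $|\det|^{it}$ gives the same bounds at $\frac12+it$, with polynomial dependence on $t$. One may also take $\pi_1=\pi_2$.

\begin{remark}
The closest earlier results are the following.
\begin{enumerate}
\item For $n=2$ with one form fixed, Zacharias \cite{Za} obtains $q^{1/2-(1-2\vartheta)/12+\eps}$ at squarefree level and trivial central characters, the fixed form being tempered. Here $\vartheta$ is an exponent towards the Ramanujan conjecture. Humphries and Yang \cite{HY}, making \cite{MV} explicit, prove $C(\pi_2)^{5/2+\eps}C(\pi_1)^{1/2-1/64+\eps}$ in general. This is not subconvex when the two conductors are equal.

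\item For $n=2$ with both forms varying, see \cite{HM} for coprime levels, and the preprint \cite{He} for a different link with Dirichlet $L$-functions. For trivial central characters, Hu, Michel and Nelson \cite{HMN} save a power of $C(\pi_1\otimes\pi_2)/C(\pi_2\otimes\tilde\pi_2)$. For equal squarefree conductors the finite part of this ratio is exactly $f$. Theorem \ref{Theorem1} is thus a bound of the same shape in all ranks, and it is not covered by their theorem even for $n=2$.

\item In higher rank, Nelson \cite{Ne}, Marshall \cite{Ma} and Hu--Nelson \cite{HN1,HN2} prove subconvexity under uniform growth conditions, which our representations do not satisfy. Mitra \cite{Mit} treats symmetric squares of certain forms of level $p^2$. Blomer \cite{Bl} bounds a second moment on $\GL_n\times\GL_n$ with both forms varying. We know of no earlier subconvex bound in the level aspect involving newforms of prime conductor on $\GL_n$ with $n\geqslant3$.
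\end{enumerate}
\end{remark}

\begin{remark}
The saving is a power of $f$, not of $q$. The method gives nothing when $\omega$ is unramified, a case which includes $\pi_2=\tilde\pi_1$. It also gives no subconvex bound for the standard $L$-function of $\pi_1$.
\end{remark}

\begin{remark}
Several ingredients are borrowed. Majorizing a period by an absolutely convergent Eisenstein series is an idea of \cite{Bl}, and pointwise bounds for mirabolic Eisenstein series in the $t$-aspect appear in \cite{Bl2}. Section \ref{SectionSum} combines the method of Burgess \cite{Bu}, Konyagin's use of dual lattices to bound multiplicative energy \cite{Ko}, and Heath-Brown's differencing \cite{HB}. For character sums and energies of generalized progressions in prime fields, see \cite{Ch,Ke,AS}. Working on a small circle around the central point follows \cite{MV}.
\end{remark}

\section{Automorphic Preliminaries}

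\subsection{Notations}

Let $d=[F:\mathbb Q]$, let $\A$ be the adele ring and $\mathfrak D$ the different, and let $\N$ denote the norm of an ideal. Put $e(t)=e^{2\pi it}$. We use the standard character $\psi$ of $F\backslash\A$ and self-dual additive measures. We set $\m=\q\mathfrak D$, and let $S$ consist of the archimedean places and the places dividing $\m$.

Let $G=\GL_n$. Let $U$ be the upper unipotent subgroup, to which $\psi$ is extended as usual, and let $P$ be the stabilizer of the row vector $e_n=(0,\dots,0,1)$. We write $\mathbf X=G(F)\backslash G(\A)^1$, where $G(\A)^1$ is the kernel of $|\det|$. At finite places $G(\OO_v)$ has volume one.

Put $V=F_\infty^n$, a real vector space of dimension $D=nd$. It carries the pairing $\langle x,y\rangle=\operatorname{Tr}\sum x_iy_i$ and the norm $\|x\|^2=\sum_{\iota,i}|\iota(x_i)|^2$, where $\iota$ runs over the $d$ complex embeddings of $F$. The norm on $F_\infty$ is defined in the same way.

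Implied constants may depend on $n,F,\eps$, and the value of $\eps$ may change from line to line. We often use that a product of bounded factors over the primes dividing $\q$ is $O(q^\eps)$.

\subsection{Local zeta integrals}

Let $\pi_v,\pi_v'$ be unitary generic representations, with Whittaker models $\mathcal W(\pi_v,\psi_v)$ and $\mathcal W(\pi'_v,\bar\psi_v)$ of smooth vectors. For $W,W'$ in these models and a Schwartz function $\Phi$, put
\[
Z_v(s,W,W',\Phi)=\int_{U(F_v)\backslash G(F_v)}W(g)W'(g)\Phi(e_ng)|\det g|^s\,dg.
\]
This converges absolutely for $\Re s\geqslant1$ \cite{JS}. We group the archimedean places together under the subscript $\infty$.

By \cite{Be,Ba}, the norm $\|W\|^2=\int_{U\backslash P}|W|^2$ is $G(F_v)$-invariant. The measure $|\det g|\,dg$ on $P\backslash G$ corresponds to the additive measure under $g\mapsto e_ng$. So, with a suitable normalization,
\begin{equation}\label{AtOne}
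Z_\infty(1,W,W',\phi)=\int_V\phi(x)\int_{U\backslash P}W(pg_x)W'(pg_x)\,dp\,dx,\qquad e_ng_x=x.
\end{equation}
In particular, for any $\phi\geqslant0$,
\begin{equation}\label{AtOneDiag}
Z_\infty(1,W,\overline W,\phi)=\|W\|^2\int_V\phi .
\end{equation}

Put $\widetilde W(g)=W(w_0{}^tg^{-1})$, with $w_0$ the long Weyl element. The map $W\mapsto\overline{\widetilde W}$ is an involution of $\mathcal W(\pi_v,\psi_v)$. By uniqueness of the invariant inner product, it multiplies all norms by one constant, whose square must be $1$. Hence
\begin{equation}\label{Involution}
\|\widetilde W\|=\|W\|.
\end{equation}

Let $\mathcal U$ be the enveloping algebra of $\operatorname{Lie}G(F_\infty)\otimes\mathbb C=\mathfrak{gl}_n(\mathbb C)^d$. Let $Y$ run through a basis of the elements of $\mathcal U$ of degree at most $3dn^2$, and put $\Sob(W)=\sum_Y\|YW\|$. For a cusp form $\varphi$ we define $\Sob(\varphi)$ likewise, using the norm of $L^2(\mathbf X)$. If $\varphi\neq0$ is factorizable, then
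\begin{equation}\label{SobRatio}
\Sob(\varphi)/\|\varphi\|=\Sob(W_\infty)/\|W_\infty\|.
\end{equation}

\begin{lemma}\label{LemmaSobolev}
For $1\leqslant\sigma\leqslant7$ we have $Z_\infty(\sigma,W,\overline W,|\phi|)\ll\Sob(W)^2$, where the implied constant is a fixed Schwartz seminorm of $\phi$.
\end{lemma}

\begin{proof}
Write $g=zak$, with $z$ central, $a=\operatorname{diag}(a_1,\dots,a_n)$, $a_n=1$, and $k$ in the maximal compact subgroup. Then
\[
|\det z|\ll\|e_ng\|^D,\qquad |\det a|\leqslant\max_{\iota,j}\big(1,|\iota(a_j/a_{j+1})|\big)^{dn^2}.
\]
Let $Y_0=\operatorname{Ad}(k^{-1})E_{j,j+1}$, taken in the factor $\iota$. Then $Y_0^mW(g)=(2\pi i\,\iota(a_j/a_{j+1}))^mW(g)$. Consequently
\[
|\det g|^{\sigma-1}|\phi(e_ng)|\,|W(g)|^2\ll(1+\|e_ng\|)^{-D-1}\sum_Y|YW(g)|^2,
\]
and \eqref{AtOneDiag} finishes the proof.
\end{proof}

\subsection{The global period}

Let $\varphi\in\pi$ and $\varphi'\in\pi'$ be factorizable cusp forms, and let $\Phi$ be a factorizable Schwartz function on $\A^n$. Put $\Theta_\Phi(g)=\sum_{0\neq\xi\in F^n}\Phi(\xi g)$. By \cite{JS}, for $\Re s>1$,
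\begin{equation}\label{Unfolding}
I(s,\varphi,\varphi',\Phi):=\int_{G(F)\backslash G(\A)}\varphi\varphi'\Theta_\Phi\,|\det|^s=\prod_vZ_v(s,W_v,W_v',\Phi_v).
\end{equation}
The factor at $v$ is $L(\pi_v\otimes\pi_v',s)$ when all the data are unramified and normalized. If $\Phi(0)=\int\Phi=0$, the integral converges absolutely for all $s$ and is entire.

If $\varphi'=\bar\varphi$, the integral has residue $c\|\varphi\|^2\int\Phi$ at $s=1$, where $c=c(n,F)>0$. Let $L^*(\pi)$ be the residue of $L^S(\pi\otimes\tilde\pi,s)$ at $s=1$. For data that are unramified and normalized outside $S$, this gives
\begin{equation}\label{Residue}
L^*(\pi)\prod_{v\in S}Z_v(1,W_v,\overline W_v,\Phi_v)=c\,\|\varphi\|^2\int\Phi .
\end{equation}

We need three further facts.
\begin{itemize}
\item The function $L(\pi_1\otimes\pi_2,s)$ is entire \cite{MW}, because $\pi_2$ is not of the form $\tilde\pi_1\otimes|\det|^{it}$ when $\omega$ is ramified.
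\item At every place, the exponents of $\pi_i$ are at most $\theta=\frac12-\frac1{n^2+1}$ in absolute value \cite{LRS,MS}. So $L(\pi_{i,v},s)$ has no pole in $\Re s>\theta$, and the local Rankin--Selberg factors have none in $\Re s>2\theta$.
\item By Li's bound \cite{Li}, and the previous fact at the places in $S$,
\begin{equation}\label{LiBound}
L^S(\pi_i\otimes\tilde\pi_i,1+\eps)\ll(qT)^\eps .
\end{equation}
\end{itemize}

\section{Estimation of the Mass in the Cusps}

\subsection{Heights of lattices}

For a lattice $L\subset V$, let $L^*$ be its dual and let $\lambda_1(L)$ be the length of a shortest non-zero vector. We define
\[
\hgt(L)=\covol(L)\,\lambda_1(L)^{-D}.
\]
The height is invariant under dilation, and $\hgt(L)\gg1$ by Minkowski's theorem. Packing balls of radius $\lambda_1(L)/2$ gives, for all $t>0$,
\begin{equation}\label{Count1}
\#\{x\in L:0<\|x\|\leqslant t\}\ll\hgt(L)\,t^D/\covol(L).
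\end{equation}
Poisson summation, together with \eqref{Count1} for $L^*$, gives for any Schwartz function $\rho$
\begin{equation}\label{Count2}
\sum_{x\in L}\rho(x)=\frac1{\covol(L)}\int_V\rho+O_\rho(\hgt(L^*)).
\end{equation}
Finally, for a lattice in any Euclidean space of fixed dimension and any point $x_0$,
\begin{equation}\label{Count3}
\#\{x\in L:\|x-x_0\|\leqslant1\}\ll\#\{x\in L:\|x\|\leqslant1\}.
\end{equation}
To see this, cover the first ball by balls of radius $\frac12$ and take differences of points. Averaging over $x_0$ shows that the right side of \eqref{Count3} is $\gg1/\covol(L)$.

For a compact open $\widehat\OO$-submodule $\LL\subset\A_{\rm fin}^n$ and $g\in G(\A)$, put
\[
\LL(g)=\{\xi g_\infty:\ \xi\in F^n,\ \xi g_{\rm fin}\in\LL\}\subset V.
\]
This is an $\OO$-stable lattice of covolume $|\det g|/\vol(\LL)$, and it depends only on $G(F)g$. Its dual is $\LL^*({}^tg^{-1})$, where $\LL^*$ is the annihilator of $\LL$ with respect to $\psi$.

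\subsection{The mean height}

\begin{proposition}\label{PropHeight}
Let $\pi\in\{\pi_1,\pi_2\}$, and let $\varphi\in\pi$ be smooth, factorizable and invariant under the principal congruence subgroup of level $\m$. Suppose that $\m\widehat\OO^n\subset\LL\subset\widehat\OO^n$. Then
\[
\int_{\mathbf X}|\varphi(g)|^2\Big(\hgt(\LL(g))+\hgt(\LL(g)^*)\Big)dg\ll(qT)^\eps\,\frac{\Sob(\varphi)^2}{L^*(\pi)}.
\]
\end{proposition}

\begin{proof}
We bound the first term under the weaker assumption $\m\widehat\OO^n\subset\LL\subset\m^{-2}\widehat\OO^n$. The second term is then bounded by the same argument, applied to $\LL^*$ and to the form $\varphi({}^tg^{-1})\in\tilde\pi$.

Let $s=1+\eps$ and $\Phi=e^{-\|x\|^2}\otimes\mathbf 1_\LL$. Embed $\mathbb R_{>0}$ diagonally in the centre of $G(F_\infty)$. For $g\in G(\A)^1$,
\[
\int_0^\infty\Theta_\Phi(tg)\,t^{Ds}\frac{dt}t\asymp\sum_{0\neq x\in\LL(g)}\|x\|^{-Ds}\gg\vol(\LL)^s\hgt(\LL(g)).
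\]
By \eqref{Unfolding} and \eqref{LiBound}, it follows that
\[
\int_{\mathbf X}|\varphi|^2\hgt(\LL(g))\ll(qT)^\eps\vol(\LL)^{-s}\prod_{v\in S}Z_v(s),
\]
where $Z_v(s)=Z_v(s,W_v,\overline W_v,\Phi_v)$.

Let $v\mid\m$, and let $M$ be the norm of the $v$-part of $\m$. Take a point $ak$ in the support of the integrand of $Z_v$, with $a$ diagonal and $k\in G(\OO_v)$. The support of $\Phi_v$ gives $|a_n|\leqslant M^2$. The invariance of $W_v$ under the principal congruence subgroup gives $|a_j/a_{j+1}|\leqslant M^2$. Hence $|\det a|\leqslant M^{O(1)}$, and $Z_v(s)\leqslant M^{O(\eps)}Z_v(1)$.

At infinity, Lemma \ref{LemmaSobolev}, \eqref{AtOneDiag} and \eqref{SobRatio} give
\[
Z_\infty(s)\ll\Sob(\varphi)^2\|\varphi\|^{-2}Z_\infty(1).
\]
We conclude by \eqref{Residue}, since $\int\Phi\asymp\vol(\LL)$ and $\vol(\LL)^{-\eps}\ll q^{O(\eps)}$.
\end{proof}

\section{A Character Sum over a Lattice}\label{SectionSum}

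Let $R=\OO/\f$ with $\f\neq\OO$. Let $\chi$ be a primitive character of $R^\times$, extended by zero to $R$. Consider an $\OO$-stable lattice $\Lambda\subset V$ with a surjective $\OO$-linear map $l:\Lambda\to R$. For $\dd\mid\f$, the sublattice $\Lambda_\dd=l^{-1}(\dd R)$ has index $\N\dd$. We set
\[
X=\frac1{\covol(\Lambda)},\qquad \HH=\max_{\dd\mid\f}\max\big(\hgt(\Lambda_\dd),\hgt(\Lambda_\dd^*)\big),
\]
and, for a Schwartz function $\phi$ on $V$,
\[
\CC=\sum_{x\in\Lambda}\chi(l(x))\phi(x).
\]
Let $B$ be any one of the quantities
\begin{equation}\label{DefB}
B=\begin{cases}
f^{1/4-1/(16n)}&\text{if $\f$ is squarefree},\\
f^{1/4-1/(96n^2)}&\text{for any }\f,\\
f_1^{1/2}+f_2^{1/4}&\text{if $\f=\f_1\f_2$ is squarefree}.
\end{cases}
\end{equation}

\begin{proposition}\label{PropSum}
We have
\[
\text{\rm(a)}\quad\CC\ll\HH\min(X,f^{1/2}),\qquad\qquad\text{\rm(b)}\quad\CC\ll\HH X^{1/2}Bf^\eps .
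\]
The implied constants are Schwartz seminorms of $\phi$ depending only on $n,F,\eps$.
\end{proposition}

\subsection{Duality}\label{SectionDuality}

Fix an additive character $e_R$ of $R$ which is non-trivial on every non-zero ideal. Put $\Lambda^\vee=\Lambda_\f^*$, and define $l^\vee:\Lambda^\vee\to R$ by
\[
e(\langle\xi,x\rangle)=e_R\big(l^\vee(\xi)l(x)\big)\qquad(x\in\Lambda).
\]
Then $l^\vee$ is $\OO$-linear and surjective, and $(\Lambda^\vee)_\dd=\Lambda_{\f/\dd}^*$. So the pair $(\Lambda^\vee,l^\vee)$ has the same value of $\HH$, and $X^\vee=f/X$.

Apply Poisson summation on the cosets of $\Lambda_\f$. Since $\sum_a\chi(a)e_R(ak)=\tau\bar\chi(k)$ for all $k\in R$, with $|\tau|=f^{1/2}$, we obtain
\[
X^{-1/2}|\CC|=(X^\vee)^{-1/2}|\CC^\vee|,\qquad\CC^\vee=\sum_{\xi\in\Lambda^\vee}\bar\chi(l^\vee(\xi))\hat\phi(\xi).
\]
The term $x=0$ of $\CC$ vanishes, so \eqref{Count1} and \eqref{Count2} give
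\begin{equation}\label{Trivial}
\CC\ll\HH X\qquad\text{and}\qquad\CC\ll X+\HH .
\end{equation}
The first of these, applied to $\CC$ and to $\CC^\vee$, proves (a). For (b) we may assume $X\leqslant f^{1/2}$ by duality, and $X\geqslant1$ by (a).

\subsection{A complete sum}

Put $r=2n$. Let $\kappa=\frac12$ in the first case of \eqref{DefB} and $\kappa=\frac1{6r}$ in the second. In both cases $B=f^{1/4-\delta}$, with $\delta=\kappa/(4r)\leqslant\frac1{32}$.

\begin{lemma}\label{LemmaMoment}
Let $h\geqslant1$ and $\mathcal B=\{b\in\OO:\|b\|\leqslant h\}$. For any coefficients $|\beta_b|\leqslant1$,
\[
\sum_{z\in R}\Big|\sum_{b\in\mathcal B}\beta_b\chi(z+b)\Big|^{2r}\ll fh^{dr}+f^{1-\kappa+\eps}h^{2dr}.
\]
\end{lemma}

\begin{proof}
Expand the power, and note that $\#\mathcal B\asymp h^d$. The tuples $(b_1,\dots,b_{2r})$ in which every entry is repeated contribute $O(fh^{dr})$. For any other tuple there is an index $j$ with
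\[
\Delta_j=\prod_{i\neq j}(b_i-b_j)\neq0 .
\]
The sum over $z$ factors over the prime powers $\p^c\,\|\,\f$. Put $p=\N\p$ and $u=\operatorname{ord}_\p\Delta_j$. We claim that the local sum has absolute value at most
\begin{equation}\label{LocalSum}
2r\,p^{c(1-\kappa)+\min(c,u)} .
\end{equation}
For $c=1$ this is Weil's bound if $u=0$, and it is trivial if $u>0$.

Let $c\geqslant2$, so that $\kappa=1/(6r)$, and put $m=\lfloor c/2\rfloor\geqslant c/3$. The claim is trivial if $u\geqslant m$, so assume $u<m$. Let $\varpi$ be a uniformizer. Then $y\mapsto\chi_\p(1+\varpi^{c-m}y)$ is a primitive additive character modulo $\p^m$. Replace $z$ by $z+\varpi^{c-m}y$ and average over $y$. This restricts the sum to the solutions of
\[
Q(z):=\sum_i\pm\prod_{k\neq i}(z+b_k)\equiv0\pmod{\p^m},
\]
where the sign is $+$ for $i\leqslant r$ and $-$ otherwise.

Since $Q(-b_j)=\pm\Delta_j$, the content of $Q$ has valuation at most $u$. Over $\overline F_\p$, write $Q$ as a constant times at most $2r$ factors $\alpha z-\alpha'$ with $\max(|\alpha|,|\alpha'|)=1$. By Gauss's lemma the constant has valuation at most $u$. So at any solution, one of the factors has absolute value at most $p^{-(m-u)/(2r)}<1$, and this forces $|\alpha|=1$ for that factor. The solutions therefore lie in $2r$ balls of this radius. Their density is at most $2r\,p^{-(m-u)/(2r)}$, which proves \eqref{LocalSum}.

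The sum over $z$ is thus $\ll f^{1-\kappa+\eps}\prod_{i\neq j}\N(b_i-b_j,\f)$. A non-zero element of an ideal $\dd$ has length $\gg(\N\dd)^{1/d}$, so
\[
\sum_{\substack{b\in\OO\\0<\|b\|\leqslant2h}}\N(b,\f)\ll\sum_{\dd\mid\f}\N\dd\cdot\frac{h^d}{\N\dd}\ll h^df^\eps .
\]
Summing over the tuples completes the proof.
\end{proof}

\subsection{Counting ratios}

\begin{lemma}\label{LemmaRatios}
Let $t_1\geqslant t_2>0$, and suppose that $\lambda_1(\Lambda_\f)>t_1$. Consider the $z\in R$ for which
\[
l(x)=z\,l(w),\qquad\|x\|\leqslant t_1,\quad\|w\|\leqslant t_2
\]
has a non-zero solution $(x,w)\in\Lambda^2$. Their number is $\ll f^\eps\HH^2X^2(t_1t_2)^D$, and there are none unless $\HH Xt_2^D\gg1$. This holds for all values of $X$.
\end{lemma}

\begin{proof}
The hypothesis forces $w\neq0$. Write $l(w)R=\dd R$ with $\dd\mid\f$. Then $x,w\in\Lambda_\dd$, and the pair $(x,w)$ allows at most $\N\dd$ values of $z$.

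By \eqref{Count1} there are $O(\HH Xt_2^D/\N\dd)$ choices for $w$. If there is at least one, this quantity is $\gg1$. There are then $O(\HH Xt_1^D/\N\dd)$ choices for $x$, including $x=0$. Now sum over $\dd$.
\end{proof}

\subsection{The Burgess argument}

We prove (b) in the first two cases of \eqref{DefB}. By \eqref{Trivial}, the bound holds if $X\leqslant f^{1/2-2\delta}$ or $\HH\geqslant f^\delta$. So we may assume that $f$ is large and that
\[
f^{7/16}\leqslant X\leqslant f^{1/2},\qquad\HH\leqslant f^{1/32}.
\]
Define $h$ by $h^{dr}=f^\kappa$, and put
\[
X'=Xh^{-D}=Xf^{-\kappa/2}\geqslant f^{3/16},\qquad\mathcal A=\{w\in\Lambda:\ \|hw\|\leqslant1,\ l(w)\in R^\times\}.
\]
M\"obius inversion and \eqref{Count2} for the lattices $h\Lambda_\dd$ give
\[
\sum_{\substack{w\in\Lambda\\ l(w)\in R^\times}}\rho(hw)=X'\prod_{\p\mid\f}\Big(1-\frac1{\N\p}\Big)\int_V\rho+O_\rho(\HH f^\eps).
\]
Hence $X'f^{-\eps}\ll\#\mathcal A\ll X'$.

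\subsubsection*{Shifting}

For $w\in\mathcal A$ and $b\in\mathcal B$ we have $\CC=\sum_x\chi(l(x+bw))\phi(x+bw)$. Fix $\rho_0\in C_c^\infty(F_\infty)$ equal to $1$ on the unit ball. The Fourier transform of $u\mapsto\rho_0(u)\phi(x+uhw)$ at $y\in F_\infty$ is
\[
\ll(1+\|x\|)^{-D-1}(1+\|y\|)^{-d-1},
\]
uniformly in $w$. We use Fourier inversion at $u=b/h$ and average over $w$ and $b$. This gives
\begin{equation}\label{Shifted}
\CC\ll\frac{f^\eps}{X'h^d}\sup_{|\beta_b|\leqslant1}\sum_{z\in R}\nu(z)\Big|\sum_{b\in\mathcal B}\beta_b\chi(z+b)\Big|,
\end{equation}
where
\[
\nu(z)=\sum_{w\in\mathcal A}\ \sum_{\substack{x\in\Lambda\\ l(x)=zl(w)}}(1+\|x\|)^{-D-1}.
\]
By \eqref{Count2} and \eqref{Count3}, we have $\sum_z\nu(z)\ll XX'$.

\subsubsection*{The second moment of $\nu$}

We claim that
\begin{equation}\label{Energy}
\sum_{z\in R}\nu(z)^2\ll f^\eps\HH^2XX'.
\end{equation}
Consider the following lattice in $V^2$ and its dual:
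\begin{align*}
\Gamma_z&=\{(x,hw):\ x,w\in\Lambda,\ l(x)=z\,l(w)\},\\
\Gamma_z^*&=\{(\xi,\eta/h):\ \xi,\eta\in\Lambda^\vee,\ l^\vee(\eta)=-z\,l^\vee(\xi)\}.
\end{align*}
The covolume of $\Gamma_z$ is $\Delta=f/(XX')\geqslant1$. Let $\lambda_1\leqslant\dots\leqslant\lambda_{2D}$ be its successive minima. By \eqref{Count3}, $\nu(z)$ is bounded by a constant times the number of points of $\Gamma_z$ in the unit ball. The standard count of lattice points and Minkowski's second theorem then give
\[
\nu(z)\ll\prod_{i=1}^{2D}\max(1,\lambda_i^{-1})\asymp\Delta^{-1}\prod_{i=1}^{2D}\max(1,\lambda_i).
\]
If $\lambda_{D+1}\geqslant1$, the first product is at most $\max(1,\lambda_1^{-D})$. Otherwise the second product is at most $\max(1,\lambda_{2D}^D)$, and $\lambda_{2D}\ll\lambda_1(\Gamma_z^*)^{-1}$ by Mahler's transference theorem.

For a lattice $\Gamma\subset V^2$, put $a(\Gamma)=\lambda_1(\Gamma)^{-D}$ if $\lambda_1(\Gamma)\leqslant1$, and $a(\Gamma)=0$ otherwise. We have shown that $\nu(z)\ll1+a(\Gamma_z)+\Delta^{-1}a(\Gamma_z^*)$. Therefore
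\begin{equation}\label{NuSquare}
\nu(z)^2\ll\nu(z)+a(\Gamma_z)^2+\Delta^{-2}a(\Gamma_z^*)^2 .
\end{equation}

Let $t\leqslant1$. We apply Lemma \ref{LemmaRatios} to $(\Lambda,l)$ with $(t_1,t_2)=(t,t/h)$, and to $(\Lambda^\vee,l^\vee)$ with $(t_1,t_2)=(ht,t)$. The hypotheses hold because
\[
\lambda_1(\Lambda_\f)^D\geqslant\frac f{X\HH}>1,\qquad\lambda_1(\Lambda^*)^D\geqslant\frac X\HH>h^D .
\]
We obtain
\begin{align*}
\#\{z:\lambda_1(\Gamma_z)\leqslant t\}&\ll f^\eps\HH^2XX'\,t^{2D},\\
\#\{z:\lambda_1(\Gamma_z^*)\leqslant t\}&\ll f^\eps\HH^2\Delta^2XX'\,t^{2D}.
\end{align*}
Both sets are empty unless $t^D\gg f^{-1}$. Summing \eqref{NuSquare} over $O(\log f)$ dyadic ranges of $t$ proves \eqref{Energy}.

\subsubsection*{Conclusion}

Apply H\"older's inequality to \eqref{Shifted}, and use \eqref{Energy} and Lemma \ref{LemmaMoment}. This gives
\begin{align*}
\CC&\ll\frac{f^\eps}{X'h^d}(XX')^{1-\frac1r}(\HH^2XX')^{\frac1{2r}}\big(f^{1-\kappa}h^{2dr}\big)^{\frac1{2r}}\\
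&=f^\eps\HH^{\frac1r}X\Big(\frac{f^{1/2}}X\Big)^{\frac1r}f^{-\frac\kappa{4r}}\ \ll\ \HH X^{1/2}f^{\frac14-\delta+\eps}.
\end{align*}
The last step uses $X\leqslant f^{1/2}$ and $r\geqslant2$.

\subsection{Factorable moduli}

We turn to the third case of \eqref{DefB}, with $1\leqslant X\leqslant f^{1/2}$. Write $\chi=\chi_1\chi_2$ according to $\f=\f_1\f_2$. Let $w,w'$ run over the points of $\Lambda_{\f_1}$ in the unit ball, whose number is $K\gg X/f_1$.

Shifting by $w$ leaves $\chi_1(l(x))$ unchanged. So the Cauchy--Schwarz inequality with the weight $(1+\|x\|^2)^{-D}$ gives
\[
K^2|\CC|^2\ll(X+\HH)\sum_{w,w'}\Big|\sum_{x\in\Lambda}\chi_2(l(x+w))\bar\chi_2(l(x+w'))\phi_{w,w'}(x)\Big|,
\]
where the $\phi_{w,w'}$ lie in a bounded set of Schwartz functions.

Put $u=l(w-w')$, and apply Poisson summation on the cosets of $\Lambda_{\f_2}$. As in Section \ref{SectionDuality}, a frequency $\xi\in\Lambda_{\f_2}^*$ determines a residue $k$ modulo $\f_2$. An ideal $\e\mid\f_2$ divides $k$ exactly when $\xi\in\Lambda_{\f_2/\e}^*$. By Weil's bound, the complete sum attached to $\xi$ is $\ll f_2^{1/2+\eps}\N(u,k,\f_2)^{1/2}$. Using \eqref{Count1} for the non-zero frequencies, we find that the sum over $x$ is
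\[
\ll f^\eps\Big(Xf_2^{-1/2}\N(u,\f_2)^{1/2}+\HH f_2^{1/2}\Big).
\]
Moreover, \eqref{Count1} for the lattices $\Lambda_{\f_1\e}$ gives, for each $w$,
\[
\sum_{w'}\N(u,\f_2)^{1/2}\ll f_2^{1/2}+f^\eps\HH K .
\]
Since $X+\HH\ll\HH X$ and $Xf_2^{-1/2}\leqslant f_1^{1/2}$, we conclude that
\[
|\CC|^2\ll f^\eps\HH X\Big(\frac XK+\HH Xf_2^{-1/2}+\HH f_2^{1/2}\Big)\ll f^\eps\HH^2X\big(f_1+f_2^{1/2}\big).
\]
This completes the proof of Proposition \ref{PropSum}. \qed

\section{Proof of Theorems \ref{Theorem1}, \ref{Theorem2} and \ref{Theorem3}}

\subsection{Choice of vectors}\label{SectionChoice}

At a finite place $v$, let $W_{i,v}$ be the newvector of $\pi_{i,v}$ \cite{JPSS}, with value $1$ at the identity. If $\psi_v$ is ramified, we first take this vector for an unramified character, and then translate it on the left by a fixed diagonal matrix with last entry $1$. For bounded $s$, this multiplies the zeta integrals by factors $\asymp1$, which we suppress.

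For $v\nmid\q$ put $\Phi_v=\mathbf 1_{\OO_v^n}$. For $v\mid\q$ put
\begin{equation}\label{DefPhi}
\Phi_v(x)=\begin{cases}\omega_v(x_n)^{-1}&\text{if }x_1,\dots,x_{n-1}\in\q\OO_v\text{ and }x_n\in\OO_v^\times,\\0&\text{otherwise.}\end{cases}
\end{equation}
At infinity we take the vectors $W_{1,\infty},W_{2,\infty}$, the function $\phi$ and the radius $\varrho<\eps$ of Proposition \ref{PropArch}.

Let $\varphi_1,\varphi_2,\Phi$ be the resulting global data, and write $I(s)=I(s,\varphi_1,\varphi_2,\Phi)$. Since $\f\neq\OO$, we have $\Phi(0)=\int\Phi=0$. So $I(s)$ is given by a convergent integral for every $s$.

Combine \eqref{Unfolding} with Lemmas \ref{LemmaNewvector} and \ref{LemmaConductor} and Proposition \ref{PropArch}. By analytic continuation,
\begin{equation}\label{LbyI}
L(\pi_1\otimes\pi_2,s)\ll T^{O(1)}q^{n-1+\eps}|I(s)|\qquad\text{for }|s-\tfrac12|=\varrho .
\end{equation}
Next apply \eqref{Residue} to $\varphi_i$ and $|\Phi|$. By \eqref{AtOneDiag}, \eqref{SobRatio} and Lemma \ref{LemmaNewvector},
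\begin{equation}\label{NormBound}
\frac{\Sob(\varphi_i)^2}{L^*(\pi_i)}\ll q^\eps\Sob(W_{i,\infty})^2\ll q^\eps T^{O(1)} .
\end{equation}

\subsection{Bounding the period}

Let $\chi$ be the primitive character of $(\OO/\f)^\times$ defined by $\prod_{v\mid\f}\omega_v^{-1}$. For $\mathfrak a\mid\q$ put $\LL_{\mathfrak a}=(\q\widehat\OO)^{n-1}\times\mathfrak a\widehat\OO$. By M\"obius inversion,
\[
\Theta_\Phi(g)=\sum_{\substack{\e\mid\q\\(\e,\f)=1}}\mu(\e)\,\CC_\e(g).
\]
Here $\CC_\e(g)$ is the sum of Section \ref{SectionSum} for
\[
\Lambda=\LL_\e(g),\qquad l(\xi g_\infty)=(\xi g_{\rm fin})_n\bmod\f .
\]
For this pair, $X=\vol(\LL_\e)/|\det g|$ and $\Lambda_\dd=\LL_{\e\dd}(g)$. Hence $\HH$ is at most
\[
\HH(g):=\sum_{\mathfrak a\mid\q}\Big(\hgt(\LL_{\mathfrak a}(g))+\hgt(\LL_{\mathfrak a}(g)^*)\Big),
\]
which is invariant under $\mathbb R_{>0}$.

Let $|s-\frac12|=\varrho$, $\sigma=\Re s$ and $g\in G(\A)^1$. We use Proposition \ref{PropSum}(a) when $X\leqslant1$ or $X\geqslant f$, and Proposition \ref{PropSum}(b) in between. Since $\vol(\LL_\e)\ll q^{1-n}$ and $B\geqslant1$, we get
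\[
\int_0^\infty|\CC_\e(tg)|\,t^{D\sigma}\frac{dt}t=\frac{\vol(\LL_\e)^\sigma}D\int_0^\infty|\CC_\e|\,X^{-\sigma}\frac{dX}X\ll T^{O(1)}q^{-\frac{n-1}2+O(\eps)}B\,\HH(g).
\]
By the Cauchy--Schwarz inequality, Proposition \ref{PropHeight} and \eqref{NormBound},
\[
\int_{\mathbf X}|\varphi_1(g)\varphi_2(g)|\,\HH(g)\,dg\ll T^{O(1)}q^\eps .
\]
Therefore $I(s)\ll T^{O(1)}q^{-(n-1)/2+O(\eps)}B$. By \eqref{LbyI},
\[
L(\pi_1\otimes\pi_2,s)\ll T^{O(1)}q^{\frac{n-1}2+O(\eps)}B\qquad\text{for }|s-\tfrac12|=\varrho .
\]
The maximum principle gives the same bound at $s=\frac12$.

The three choices of $B$ in \eqref{DefB} give the three theorems. For the last assertion of Theorem \ref{Theorem3}, choose $\f_1\mid\f$ with $f^{1/3-\eta}\leqslant f_1\leqslant f^{1/3}$. \qed

\section{Local Computations}

\subsection{Places dividing the conductor}

Let $v$ correspond to a prime $\p$ of norm $p$, with $\p^c\,\|\,\q$ and $c\geqslant1$. Both representations are ramified at $v$, so we can write
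\[
L(\pi_{1,v},s)=\prod_{i=1}^{n-1}(1-\alpha_ip^{-s})^{-1},\qquad L(\pi_{2,v},s)=\prod_{j=1}^{n-1}(1-\alpha'_jp^{-s})^{-1},
\]
where some parameters may be zero. Put $L_v^\flat(s)=\prod_{i,j}(1-\alpha_i\alpha'_jp^{-s})^{-1}$.

Let $K_0\subset G(\OO_v)$ be the subgroup of matrices with last row $\equiv(0,\dots,0,*)$ modulo $\p^c$. Then $\vol(K_0)\asymp p^{-c(n-1)}$. The following computation is of a standard kind; compare \cite{Jo}.

\begin{lemma}\label{LemmaNewvector}
With the data of Section \ref{SectionChoice},
\[
Z_v(s,W_{1,v},W_{2,v},\Phi_v)=\vol(K_0)L_v^\flat(s),\qquad Z_v(1,W_{i,v},\overline W_{i,v},|\Phi_v|)\ll\int|\Phi_v| .
\]
\end{lemma}

\begin{proof}
Write $g=\varpi^\mu k$, with $\mu\in\mathbb Z^n$ and $k\in G(\OO_v)$. By \eqref{DefPhi}, $\Phi_v(e_ng)\neq0$ exactly when $\mu_n=0$ and $k\in K_0$. The vector $W_{i,v}$ transforms under $K_0$ by $\omega_{i,v}(k_{nn})$, so the integrand does not depend on $k$.

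For $\mu_n=0$, the formula of Miyauchi and Matringe \cite{Miy,Mat} states that $W_{1,v}(\varpi^\mu)=\delta_0^{1/2}(\varpi^\mu)s_\mu(\alpha)$ if $\mu$ is a partition, and that it vanishes otherwise. Here $\delta_0$ is the modular character of the Borel subgroup, and $s_\mu$ is the Schur polynomial in $n-1$ variables. The same formula holds for $W_{2,v}$. Cauchy's identity now gives the first assertion.

In the same way, the second integral for $i=1$ equals $\vol(K_0)\prod_{i,j}(1-\alpha_i\bar\alpha_j/p)^{-1}$. The product is bounded because $|\alpha_i|\leqslant p^\theta$, and $\int|\Phi_v|\asymp\vol(K_0)$. The case $i=2$ is identical.
\end{proof}

We write $c(\cdot)$ for conductor exponents at $v$.

\begin{lemma}\label{LemmaConductor}
Under Hypothesis \ref{Hyp}, we have $c(\pi_{1,v}\otimes\pi_{2,v})=(2n-2)c+c(\omega_v)$. Moreover
\[
L(\pi_{1,v}\otimes\pi_{2,v},s)=(1-\gamma p^{-s})^{-1}L_v^\flat(s)\qquad\text{with }|\gamma|\leqslant1 .
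\]
\end{lemma}

\begin{proof}
Let $\rho_i$ be the Weil--Deligne representation attached to $\pi_{i,v}$. A ramified indecomposable representation $\tau$ of dimension at least two satisfies $c(\det\tau)<c(\tau)$. So if $c(\omega_{i,v})=c$, then $\rho_i=\eta_i\oplus u_i$, where $\eta_i$ is a character of conductor exponent $c$ and $u_i$ is unramified. The character $\eta_i$ is unitary, because it is the only ramified summand and $\bar\pi_{i,v}\simeq\tilde\pi_{i,v}$.

Suppose first that $c(\omega_{1,v})=c$. The summand $u_1\otimes\rho_2$ has conductor exponent $(n-1)c$ and $L$-factor $L_v^\flat(s)$. For the summand $\eta_1\otimes\rho_2$ there are two cases.
\begin{itemize}
\item If $c(\omega_{2,v})=c$, its conductor exponent is $(n-1)c+c(\omega_v)$ and its $L$-factor is $L(\eta_1\eta_2,s)$.
\item If $c(\omega_{2,v})<c$, then $c(\omega_v)=c$, and every irreducible constituent $\tau$ of $\rho_2$ has $c(\tau)<c\dim\tau$. Comparing slopes gives $c(\eta_1\otimes\tau)=c\dim\tau$. So the conductor exponent is $nc$ and the $L$-factor is $1$.
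\end{itemize}
The case $c(\omega_{2,v})=c$ is symmetric.

In the remaining case, $c=1$ and both central characters are unramified. Then $\rho_i=\eta_i\mathrm{Sp}(2)\oplus u_i$, with $u_i$ unramified and $\eta_i$ unramified and unitary. Since $\mathrm{Sp}(2)\otimes\mathrm{Sp}(2)=\mathrm{Sp}(3)\oplus1$, the conductor exponent is $2+2(n-2)$ and the $L$-factor is $L(\eta_1\eta_2,s)L_v^\flat(s)$.
\end{proof}

\subsection{Archimedean places}

\begin{proposition}\label{PropArch}
Let $0<\eps<\frac14$. There exist $W_1\in\mathcal W(\pi_{1,\infty},\psi_\infty)$, $W_2\in\mathcal W(\pi_{2,\infty},\bar\psi_\infty)$, a non-negative $\phi\in C_c^\infty(V)$ and a radius $0<\varrho<\eps$ with the following properties. The norms $\Sob(W_i)$ and each fixed Schwartz seminorm of $\phi$ are $\ll T^{O(1)}$, and
\[
|Z_\infty(s,W_1,W_2,\phi)|\gg T^{-O(1)}\qquad\text{for }|s-\tfrac12|=\varrho .
\]
\end{proposition}

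\begin{proof}
Fix a non-zero factorizable $\beta\in C_c^\infty(U\backslash P,\psi_\infty)$. By \cite{J2,Kem}, there are smooth vectors with $W_1|_P=\beta$ and $W_2|_P=\bar\beta$.

\smallskip\noindent\emph{Step 1: Sobolev norms.}
This step follows ideas of \cite{J2}. Let $\mathcal Z$ be the centre of $\mathcal U$, and let $\mathcal U_P$ be the enveloping algebra of $P$. Let $\mathcal J$ be the right ideal generated by the elements $Y-d\psi(Y)$ with $Y\in\operatorname{Lie}U$. We claim that
\begin{equation}\label{Enveloping}
\mathcal U=\mathcal J+\mathcal U_P\mathcal Z .
\end{equation}

It suffices to treat one factor $\mathfrak{gl}_n(\mathbb C)$. Give $E_{ij}$ the degree $1+i-j$. The induced filtration of $\mathcal U/\mathcal J$ vanishes in negative degrees. Its graded space is the ring of polynomials in the entries of a matrix $(x_{ij})$, where $x_{i,i+1}$ is a non-zero constant and $x_{ij}=0$ for $j>i+1$.

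The $k$-th coefficient of the characteristic polynomial of this matrix is the symbol of an element of $\mathcal Z$. It equals a non-zero multiple of $x_{n,n-k+1}$, plus a polynomial in the first $n-1$ rows and the $x_{nj}$ with $j>n-k+1$. So these coefficients and the first $n-1$ rows generate the ring. Induction on the degree proves \eqref{Enveloping}.

For $Y\in\mathcal U$ and $p\in P$, the value $YW_1(p)$ is the value at the identity of $(\operatorname{Ad}(p)Y)\pi_1(p)W_1$. Evaluation at the identity annihilates $\mathcal J$, and a fixed element of $\mathcal Z$ acts by a scalar $\ll T^{O(1)}$. By \eqref{Enveloping}, $YW_1|_P$ is a combination of derivatives of $\beta$, with coefficients $\ll T^{O(1)}$ on a fixed compact set representing the support of $\beta$. Hence $\|YW_1\|\ll T^{O(1)}$ for each fixed $Y$. The same holds for $W_2$, and by \eqref{Involution} also for $\widetilde W_1$ and $\widetilde W_2$.

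\smallskip\noindent\emph{Step 2: the value at $s=1$.}
For $x$ near $e_n$, let $g_x$ be the identity matrix with its last row replaced by $x$. By unitarity and Step 1,
\[
\|\pi_i(g_x)W_i-W_i\|\ll T^{O(1)}\|x-e_n\| .
\]
Let $\phi$ be a fixed factorizable non-negative bump function, rescaled to have integral $1$ and support within $T^{-C}$ of $e_n$. Write $Z(s)=Z_\infty(s,W_1,W_2,\phi)$. If $C$ is large enough, \eqref{AtOne} gives $|Z(1)|\geqslant\frac12\|\beta\|^2$.

\smallskip\noindent\emph{Step 3: moving to the central point.}
The archimedean factor of $L(\pi_1\otimes\pi_2,s)$ is $L_\infty(s)=\prod_j\Gamma_{\mathbb R}(s+\mu_j)$, with $\mu_j\ll T$ and $\Re\mu_j\geqslant-2\theta$. By \cite{J1}, the quotient $Z(s)/L_\infty(s)$ is entire, $Z(s)$ is bounded at infinity in vertical strips, and
\[
|Z(s)|=\Big|\frac{L_\infty(s)}{L_\infty(1-\bar s)}\Big|\cdot\big|Z_\infty(1-s,\widetilde W_1,\widetilde W_2,\hat\phi)\big| .
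\]
Let $Q$ be the monic polynomial whose zeros are the poles of $L_\infty$ in $\Re s\geqslant-7$, counted with multiplicity. It has bounded degree, and $|Q(1)|\gg1$ since $2\theta<1$.

The function $QZ$ is holomorphic for $-6\leqslant\Re s\leqslant7$. On the right edge it is $\ll(T+|s|)^{O(1)}$, by Lemma \ref{LemmaSobolev} and the Cauchy--Schwarz inequality. The same bound holds on the left edge, by the functional equation and Stirling's formula. The Phragm\'en--Lindel\"of principle therefore gives $|QZ|\leqslant T^{O(1)}$ on the disc $|s-1|\leqslant6$. By Step 2, $|Q(1)Z(1)|\gg1$.

We now use the minimum modulus theorem \cite[Lecture 11]{Le}. It states that if $\Psi$ is holomorphic and bounded by $M$ on $|s-1|\leqslant6$, with $\Psi(1)=1$, then $|\Psi|\geqslant M^{-O_\eps(1)}$ on $|s-1|\leqslant1$, outside discs whose radii sum to at most $\eps/4$. Apply it to $\Psi=QZ/(Q(1)Z(1))$. Some circle $|s-\frac12|=\varrho$ with $0<\varrho<\eps$ avoids these discs and the zeros of $Q$. On this circle $|Q|\leqslant T^{O(1)}$, and the proposition follows.
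\end{proof}

\begin{thebibliography}{JPSS}
\bibitem[AS]{AS} A. Alsetri and X. Shao, \emph{Burgess-type character sum estimates over generalized arithmetic progressions of rank 2}, arXiv:2509.07765.
\bibitem[Ba]{Ba} E. M. Baruch, \emph{A proof of Kirillov's conjecture}, Ann. of Math. 158 (2003).
\bibitem[Be]{Be} J. Bernstein, \emph{$P$-invariant distributions on $\GL(N)$ and the classification of unitary representations of $\GL(N)$}, Lecture Notes in Math. 1041, 1984.
\bibitem[Bl1]{Bl} V. Blomer, \emph{Period integrals and Rankin--Selberg $L$-functions on $\GL(n)$}, Geom. Funct. Anal. 22 (2012).
\bibitem[Bl2]{Bl2} V. Blomer, \emph{Epstein zeta-functions, subconvexity, and the purity conjecture}, J. Inst. Math. Jussieu 19 (2020).
\bibitem[Bu]{Bu} D. A. Burgess, \emph{On character sums and $L$-series. II}, Proc. London Math. Soc. 13 (1963).
\bibitem[Ch]{Ch} M.-C. Chang, \emph{On a question of Davenport and Lewis and new character sum bounds in finite fields}, Duke Math. J. 145 (2008).
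\bibitem[DJN]{DJN} J. Dobrowolski, S. Jana and R. Nunes, \emph{Regularized spectral expansion of a Rankin--Selberg period and moments}, arXiv:2609.01358.
\bibitem[HB]{HB} D. R. Heath-Brown, \emph{Hybrid bounds for Dirichlet $L$-functions}, Invent. Math. 47 (1978).
\bibitem[He]{He} P. E. Herman, \emph{Subconvexity for the Rankin--Selberg $L$-function in both levels}, arXiv:1303.4459.
\bibitem[HM]{HM} R. Holowinsky and R. Munshi, \emph{Level aspect subconvexity for Rankin--Selberg $L$-functions}, arXiv:1203.1300.
\bibitem[HMN]{HMN} Y. Hu, Ph. Michel and P. Nelson, \emph{The subconvexity problem for Rankin--Selberg and triple product $L$-functions}, arXiv:2207.14449.
\bibitem[HN1]{HN1} Y. Hu and P. Nelson, \emph{Subconvex bounds for $U_{n+1}\times U_n$ in horizontal aspects}, arXiv:2309.06314.
\bibitem[HN2]{HN2} Y. Hu and P. Nelson, \emph{The subconvexity bound for standard $L$-function in level aspect}, arXiv:2503.12310.
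\bibitem[HY]{HY} P. Humphries and L. Yang, \emph{Rankin--Selberg subconvexity via spectral reciprocity}, arXiv:2606.11451.
\bibitem[J1]{J1} H. Jacquet, \emph{Archimedean Rankin--Selberg integrals}, Contemp. Math. 489, 2009.
\bibitem[J2]{J2} H. Jacquet, \emph{Distinction by the quasi-split unitary group}, Israel J. Math. 178 (2010).
\bibitem[JPSS]{JPSS} H. Jacquet, I. Piatetski-Shapiro and J. Shalika, \emph{Conducteur des repr\'esentations du groupe lin\'eaire}, Math. Ann. 256 (1981).
\bibitem[JS]{JS} H. Jacquet and J. Shalika, \emph{On Euler products and the classification of automorphic representations. I}, Amer. J. Math. 103 (1981).
\bibitem[Jo]{Jo} Y. Jo, \emph{The local period integrals and essential vectors}, arXiv:2106.08234.
\bibitem[Kem]{Kem} A. Kemarsky, \emph{A note on the Kirillov model for representations of $\GL_n(\mathbb C)$}, C. R. Math. Acad. Sci. Paris 353 (2015).
\bibitem[Ker]{Ke} B. Kerr, \emph{Some multiplicative equations in finite fields}, arXiv:1903.08841.
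\bibitem[Ko]{Ko} S. V. Konyagin, \emph{Estimates of character sums in finite fields}, Math. Notes 88 (2010).
\bibitem[Le]{Le} B. Ya. Levin, \emph{Lectures on entire functions}, Transl. Math. Monogr. 150, 1996.
\bibitem[Li]{Li} X. Li, \emph{Upper bounds on $L$-functions at the edge of the critical strip}, Int. Math. Res. Not. (2010).
\bibitem[LRS]{LRS} W. Luo, Z. Rudnick and P. Sarnak, \emph{On the generalized Ramanujan conjecture for $\GL(n)$}, Proc. Sympos. Pure Math. 66, 1999.
\bibitem[Mar]{Ma} S. Marshall, \emph{Subconvexity for $L$-functions on $\mathrm U(n)\times\mathrm U(n+1)$ in the depth aspect}, arXiv:2309.16667.
\bibitem[Mat]{Mat} N. Matringe, \emph{Essential Whittaker functions for $\GL(n)$}, Doc. Math. 18 (2013).
\bibitem[MV]{MV} Ph. Michel and A. Venkatesh, \emph{The subconvexity problem for $\GL_2$}, Publ. Math. IH\'ES 111 (2010).
\bibitem[Mit]{Mit} P. Mitra, \emph{The subconvexity problem for symmetric square $L$-functions in level aspect}, arXiv:2609.04155.
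\bibitem[Miy]{Miy} M. Miyauchi, \emph{Whittaker functions associated to newforms for $\GL(n)$ over $p$-adic fields}, J. Math. Soc. Japan 66 (2014).
\bibitem[MW]{MW} C. M\oe glin and J.-L. Waldspurger, \emph{Le spectre r\'esiduel de $\GL(n)$}, Ann. Sci. \'Ecole Norm. Sup. 22 (1989).
\bibitem[MS]{MS} W. M\"uller and B. Speh, \emph{Absolute convergence of the spectral side of the Arthur trace formula for $\GL_n$}, Geom. Funct. Anal. 14 (2004).
\bibitem[Ne]{Ne} P. Nelson, \emph{Bounds for standard $L$-functions}, arXiv:2109.15230.
\bibitem[Ve]{Ve} A. Venkatesh, \emph{Sparse equidistribution problems, period bounds and subconvexity}, Ann. of Math. 172 (2010).
\bibitem[Za]{Za} R. Zacharias, \emph{Periods and reciprocity II}, arXiv preprint, December 2019.
\end{thebibliography}

\end{document}
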